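\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\one}{\mathbf{1}}

\title{The spectral threshold of a spanning graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every $n$-vertex graph $H$ we determine, up to a constant in the exponent, how large $d/\lambda$ must be to force a copy of $H$ in an $(n,d,\lambda)$-graph. If $H$ has maximum degree at most $\Delta$ and $1$-density $m_1$, and $\rho=n^{1-1/m_1}$, then $d/\lambda\ge\Delta^{O(1)}\rho^2$ suffices, and a fixed power of $\max\{\Delta(H),\rho\}$ is necessary. Once $d/\lambda\geq\exp(O(\sqrt{\log n\log\Delta}))$, a ratio of $O(\Delta^{3/2}\rho)$ is enough, which is sharp for odd cycles.
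\par In particular, we characterise the spanning graphs that are forced by a constant spectral ratio. This extends the recent solutions of the Krivelevich--Sudakov conjecture on Hamilton cycles and of the Alon--Krivelevich--Sudakov problem on spanning trees.
\end{abstract}

\section{Introduction}

Which spanning subgraphs does a spectral gap guarantee? For $\mathbb G(n,p)$ the corresponding question has a general answer, since the theorem of Frankston, Kahn, Narayanan and Park~\cite{FKNP} locates thresholds up to a logarithm by a counting argument. Sparse pseudorandom graphs have instead been studied one family of subgraphs at a time. Recall that an $(n,d,\lambda)$-graph is a $d$-regular graph on $n$ vertices, with $d\geq1$, all of whose adjacency eigenvalues apart from the first are at most $\lambda$ in absolute value (see~\cite{KS}). The \emph{spectral threshold} $R(H)$ of an $n$-vertex graph $H$ is the largest value of $d/\lambda$ for which some $(n,d,\lambda)$-graph contains no copy of $H$. If there is no such graph, we set $R(H)=1$.

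\begin{question}\label{question}
How large is $R(H)$? For which graphs $H$ is it bounded independently of $n$?
\end{question}

Two special cases have received most of the attention. Krivelevich and Sudakov conjectured that the Hamilton cycle has bounded spectral threshold, and Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} proved this. Alon, Krivelevich and Sudakov~\cite{AKS} asked whether the same holds for trees $T$ of maximum degree at most $\Delta$. Han and Yang~\cite{HY} showed that $R(T)\le\Delta^{O(\sqrt{\log n})}$. Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP} reduced this to $O_\Delta(\log^3n)$ using sorting networks, and their method also gives factors of cycles of length $\Theta(\log^3n)$ at a ratio of order $\log^3 n$. Very recently, Chen and Zhang~\cite{CZ} settled the problem by proving that $R(T)=O(\Delta^4)$.

Much less is known when $H$ has many cycles. Morris's theorem on triangle factors and $2$-factors~\cite{Morris} and the sparse blow-up lemma~\cite{ABHKP} need $d$ to be a large power of $n$. In graphs of constant degree, Dragani\'c, Krivelevich and Nenadov~\cite{DKN} find subdivisions with paths of logarithmic length, but these are not spanning.

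We answer Question~\ref{question} for all graphs $H$, up to a constant in the exponent. For a connected graph $F$, let $c(F):=e(F)-|F|+1$ be its cycle rank. For an $n$-vertex graph $H$, let
\[\rho(H):=\max_F\, n^{c(F)/e(F)},\]
where $F$ ranges over the connected subgraphs of $H$ with at least one edge (and $\rho(H):=1$ if there are none). Thus $\rho(H)=n^{1-1/m_1(H)}$, where $m_1(H)=\max_F e(F)/(|F|-1)$ is the $1$-density. This parameter is familiar from random graphs. If $H$ has bounded degree, then $\mathbb G(n,p)$ typically contains $H$ once $np$ is a large multiple of $\rho(H)\log n$ (see~\cite{FKNP,KMP}), and for factors of a fixed strictly balanced graph this is tight up to a power of the logarithm~\cite{JKV}.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for all $\Delta\ge2$. If $H$ is an $n$-vertex graph with maximum degree at most $\Delta$, then every $(n,d,\lambda)$-graph with $d/\lambda\ge\Delta^C\rho(H)^2$ contains $H$.
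\end{theorem}

When $d/\lambda$ is somewhat larger, we can remove the square. The spectral ratio then does the work that the average degree does in a random graph.

\begin{theorem}\label{thm:linear}
There is an absolute constant $C$ such that, for $\Delta$ and $H$ as above, every $(n,d,\lambda)$-graph with
\[d/\lambda\ge\max\Big\{C\Delta^{3/2}\rho(H),\ \exp\big(C\sqrt{\log n\log\Delta}\big)\Big\}\]
contains $H$.
\end{theorem}

For each fixed odd $k\geq 3$, constructions of Alon and of Alon and Kahale (see~\cite[Section~3]{KS}) give infinitely many $(n,d,\lambda)$-graphs with $d/\lambda=\Theta(n^{1/k})$ and no $k$-cycle. So Theorem~\ref{thm:linear} is sharp up to a constant factor whenever $H$ consists of disjoint $k$-cycles and isolated vertices. For general $H$, both parameters in Theorem~\ref{thm:main} are necessary.

\begin{corollary}\label{cor:threshold}
There are absolute constants $c,C>0$ such that every graph $H$ satisfies
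\[cX^{1/4}\le R(H)\le X^C,\qquad\text{where } X:=\max\{2,\Delta(H),\rho(H)\}.\]
\end{corollary}

This also answers the second part of Question~\ref{question}. Call $H$ \emph{$\ell$-path-degenerate} if every subgraph $F\subseteq H$ with minimum degree at least two contains a path on at least $\ell$ vertices, all of which have degree two in $F$.

\begin{corollary}\label{cor:constant}
Let $(H_n)$ be a sequence of graphs with $|H_n|=n$. Then $R(H_n)=O(1)$ if and only if $\Delta(H_n)=O(1)$ and $H_n$ is $\Omega(\log n)$-path-degenerate.
\end{corollary}

Trees and Hamilton cycles are the simplest examples. Euler's formula gives $\rho(H)\le n^{2/g}$ for a planar graph of girth at least $g$. Hence, if $d/\lambda\ge\Delta^{2C}$, Theorem~\ref{thm:main} provides every spanning planar graph with maximum degree at most $\Delta$ and girth at least $8\log n/\log(d/\lambda)$. It likewise provides every spanning subdivision with paths of at least this length, with trees attached, subject to the same degree bound. Results on cycle factors and spanning subdivisions of this kind were obtained for $\mathbb G(n,p)$ by Cohen Antonir, Lichev and Zhukovskii~\cite{CLZ}.

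The combinatorial approach in~\cite{DMMPS,HMMP} closes cycles inside a linking structure, whose paths are longer than we can afford. We count embeddings instead. Our starting point is the expansion used for trees by Chen and Zhang~\cite{CZ}, who credit its underlying idea to Han and Zhan. We also take from~\cite{CZ} a sparsification lemma (Lemma~\ref{lem:sparsify}), the use of auxiliary variables to encode injectivity, and the idea of taking an $\ell_2$-norm over all shapes of subtrees. Their estimates for the terms of the expansion are specific to trees. We replace them by a new argument, based on truncated random fields and Gaussian concentration, which applies to trees attached to an arbitrary graph. For trees alone, the exponent of $\Delta$ in~\cite{CZ} is much better than ours.

\section{Proof overview}\label{sec:overview}

Both theorems follow from the next statement, in which large girth may be traded against the spectral ratio.

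\begin{theorem}\label{thm:technical}
There is an absolute constant $C_{\ref{thm:technical}}$ with the following property. Let $\Delta\ge2$, let $H$ be an $n$-vertex graph with maximum degree at most $\Delta$, and let $G$ be an $(n,d,\delta d)$-graph. Let $r\ge1$ be a real number such that either $r=1$, or $G$ has girth greater than $r$ and $(d/\delta)^r\le n$. Put $\gamma:=r\log(1/\delta)/\log n$ and $\kappa:=C_{\ref{thm:technical}}\Delta$. If
\begin{equation}\label{eq:hyp}
\delta\rho(H)\le\kappa^{-3/2}\qquad\text{and}\qquad\delta^\gamma\le\kappa^{-128},
\end{equation}
then $G$ contains $H$.
\end{theorem}

Let $V(G)=[n]$, let $P$ be the adjacency matrix of $G$ divided by $d$, let $\Pi$ be the matrix with all entries $1/n$, and put $W:=P-\Pi$. Up to scaling, the number of embeddings is the sum of $\prod_{uv\in E(H)}(1+nW(\pi(u),\pi(v)))$ over all bijections $\pi\colon V(H)\to[n]$. Expanding the product and applying inclusion--exclusion leads to the following objects. Fix a linear order on $V(H)$, and call a connected subgraph of $H$ with at least one edge a \emph{piece}.

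\begin{definition}\label{def:diagram}
A \emph{diagram} $Q$ consists of a set of vertex-disjoint pieces, a \emph{root} vertex in one of them, and, for each of the other pieces, an \emph{anchor} vertex in that piece and a \emph{partner} vertex in a different piece. The partners are distinct, and repeatedly moving from a piece to the piece containing its partner always leads to the piece containing the root. The \emph{layer} of a piece, and of its vertices, is one more than the number of moves needed. A vertex is \emph{marked} if it precedes the anchor of its piece.
\end{definition}

We regard $Q$ as a connected graph with two kinds of edges. Its \emph{steps} are the edges of the pieces, and its \emph{links} join each anchor to its partner. Links are bridges, so $c(Q)$ is the sum of the cycle ranks of the pieces. If $Q$ has $m$ steps, then $|Q|\le2m$.

A \emph{labelling} is a map $\varphi\colon V(Q)\to[n]$ that takes equal values at the two ends of each link. It is \emph{proper} if, for each $i$, it is injective on the set formed by layer $i$ and the marked vertices of layer $i+1$. Let
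\[w(\varphi):=\prod_{\text{steps }uv}W(\varphi(u),\varphi(v)),\qquad \val(Q):=\sum_{\varphi\text{ proper}}w(\varphi).\]
Most of our work goes into the following bound.

\begin{lemma}\label{lem:diagram}
Under the hypotheses of Theorem~\ref{thm:technical}, every diagram $Q$ with $m$ steps satisfies $n^{c(Q)}|\val(Q)|\le n(10^6\Delta)^{-m}$.
\end{lemma}

To prove it, we write $\val(Q)$ as the expectation of a sum over \emph{all} labellings, with bounded random weights on the vertices. Whatever these weights are, each step lying on a cycle gains a factor of $\delta$. This pays for $n^{c(Q)}$ and explains the first condition in~\eqref{eq:hyp}.

The trees hanging off the cycles are harder. Summing over such a tree gives a function of the label at which it is attached, and this function is small in $\ell_2$ but need not be small pointwise. We therefore truncate it at the heights $1,4,16,\dots$. The truncated functions depend on the weights in a Lipschitz way, so they are concentrated, and the girth condition makes their means almost the same at all vertices. It follows that truncation is very unlikely to affect many given labels. The terms in which it does can then be discarded after taking absolute values.

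\section{Preliminaries}

\subsection{Notation}
Logarithms are natural. We write $\|T\|$ for the operator norm of a matrix $T$, and $\one_Z$ for the indicator vector of $Z\subseteq[n]$. From now on, $C$ denotes an absolute constant that does not depend on $C_{\ref{thm:technical}}$ and may change from line to line.

\subsection{Concentration bounds}
Let $\zeta=4e^{i\alpha}$, where $\alpha\in[0,2\pi]$ has density $(1+\frac12\cos\alpha)/2\pi$. Then $\E\zeta=1$ and $\E\zeta^k=0$ for $k\ge2$. So a monomial in independent copies of $\zeta$ has expectation $1$ if it is squarefree, and $0$ otherwise.

\begin{lemma}\label{lem:concentration}
Let $Y$ be a real function of finitely many independent copies of $\zeta$ that is $L$-Lipschitz for the Euclidean norm. Then $\mathbb P(Y\ge\E Y+t)\le\exp(-t^2/1000L^2)$ for all $t\geq0$.
\end{lemma}
\begin{proof}
The density of $\alpha$ is at least $1/4\pi$, so the quantile coupling expresses $\zeta$ as a $21$-Lipschitz function of a standard Gaussian. Now apply the Gaussian concentration inequality~\cite[Theorem~5.6]{BLM}.
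\end{proof}

\subsection{Properties of $(n,d,\lambda)$-graphs}
In the setting of Theorem~\ref{thm:technical}, the matrix $W$ is symmetric, annihilates constant vectors, and has $\|W\|\le\delta$. Its entries are bounded in absolute value by $1$ and by the corresponding entries of $P+\Pi$. Also,
\begin{equation}\label{eq:powers}
(P+\Pi)^j=W^j+2^j\Pi\qquad\text{for }j\ge1.
\end{equation}
A graph with an edge has an eigenvalue at most $-1$, so $\delta>1/n$. Hence $\gamma\le1$ in both cases of the theorem, and \eqref{eq:hyp} gives $\delta\le\kappa^{-128}$. We will use this to assume that $\delta$ is small.

We need two further results. The first is used for Theorem~\ref{thm:main} and for the lower bounds, and the second only for the lower bounds.

\begin{lemma}[{Chen--Zhang~\cite[Lemma~2]{CZ}}]\label{lem:sparsify}
There is an absolute constant $C_0\ge1$ such that the following holds for all sufficiently large integers $D$. Every $(n,d,\lambda)$-graph with $d/\lambda\ge100D$ has a spanning subgraph that is an $(n,d',C_0d'/\sqrt D)$-graph, with $d'=2D+O(\sqrt D)$ and with girth greater than $\log n/\log(240D)$.
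\end{lemma}

\begin{lemma}[Cook--Goldstein--Johnson~\cite{CGJ}]\label{lem:CGJ}
If $1\leq d\le n^{2/3}$ and $dn$ is even, then a uniformly random $d$-regular graph on $[n]$ is an $(n,d,C\sqrt d)$-graph with probability at least $1-1/n$.
\end{lemma}

\subsection{Graph sums}
The \emph{bridge tree} of a connected graph is obtained by contracting each of its $2$-edge-connected components.

\begin{theorem}[Mingo--Speicher~\cite{MS}]\label{thm:MS}
Let $K$ be a connected multigraph, with loops allowed, whose bridge tree has $t$ leaves. Give each edge $e$ an orientation $(e^-,e^+)$ and a complex $n\times n$ matrix $T_e$. Then
\[\Big|\sum_{\varphi\colon V(K)\to[n]}\ \prod_eT_e(\varphi(e^-),\varphi(e^+))\Big|\le n^{\max\{1,t/2\}}\prod_e\|T_e\|.\]
\end{theorem}

The \emph{core} $Q^\circ$ of a diagram $Q$ is obtained by repeatedly deleting vertices of degree one other than the root. Labellings of $Q^\circ$ and their weights are defined as for $Q$.

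\begin{lemma}\label{lem:core}
Suppose that $Q^\circ$ has $m_c$ steps that lie on cycles and $m_b$ other steps. For $u\in V(Q^\circ)$, let $f_u\colon[n]\to\mathbb C$ satisfy $|f_u|\le1$. Then
\[\Big|\sum_{\varphi}w(\varphi)\prod_uf_u(\varphi(u))\Big|\le n2^{m_b}\delta^{m_c}\min\{1,\ \delta^{m_b}n^{c(Q)/2}\},\]
where the sum is over all labellings of $Q^\circ$.
\end{lemma}
\begin{proof}
Put $W$ on each step and the identity on each link, and represent $f_u$ by a loop carrying a diagonal matrix. Every leaf of the bridge tree of $Q^\circ$ contains the root or a cycle, so there are at most $c(Q)+1$ leaves. Theorem~\ref{thm:MS} now gives the second bound in the minimum.

For the first, let $K$ be a $2$-edge-connected component of $Q^\circ$, with any vertex weights bounded by $1$. Fix $u\in V(K)$, and let $T(x)$ be the weighted sum over labellings of $K$ with $\varphi(u)=x$. Glue $2N$ copies of $K$ at $u$, conjugating the weights in half of them. The result has no bridges, so Theorem~\ref{thm:MS} gives $\sum_x|T(x)|^{2N}\le n\delta^{2Ne(K)}$. Letting $N\to\infty$ shows that $|T(x)|\le\delta^{e(K)}$ for every $x$. Now sum out the components from the leaves of the bridge tree towards the root. In the supremum norm, crossing a step costs a factor of at most $2$ and crossing a link costs nothing. Finally, there are $n$ labels for the root.
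\end{proof}

\section{Random fields}\label{sec:fields}

Throughout this section we assume the hypotheses of Theorem~\ref{thm:technical} and fix a diagram $Q$ with $m$ steps and $J$ layers.

A \emph{position} is a pair $(i,x)\in[J]\times[n]$, and a \emph{field} is a function $f$ from the positions to a Hilbert space. We write $|f|$ for the real field $p\mapsto\|f(p)\|$, and $\|f\|_2$ for the $\ell_2$-norm of $|f|$ over all positions. Inequalities between real fields are pointwise. An $n\times n$ matrix acts on fields through the second coordinate. Thus $|Wf|\le(P+\Pi)|f|$, and $W$ contracts the $\ell_2$-norm in each layer by a factor of $\delta$. We also use the operator
\[(Mf)(i,x):=\sum_{j=i}^J2^{i-j-1}f(j,x).\]
Its coefficients are nonnegative, with row and column sums at most $1$, and it commutes with $P$ and $\Pi$.

Let $\omega$ be a collection of independent copies of $\zeta$, denoted by $z(i,x)$ for $0\le i\le J$ and by $\xi_h(i,x)$ for $h\in[m]$ and $i\in[J]$, where $x\in[n]$.

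Call an integer $h\geq1$ a \emph{stage} if it is a power of $4$ and either $h\le r$ or $h\ge r/\gamma$. Note that $1$ is a stage and that $\delta^{r/\gamma}=1/n$. Let $\tau_h:=\delta^{h/8}$ if $h$ is a stage and $\tau_h:=1$ otherwise, and put $\Lambda_h:=\prod_{j\le h}\tau_j^{-1}$.

\subsection{Construction}
The coordinates of our fields are indexed by finite expressions that describe rooted trees.
\begin{itemize}
\item A \emph{vertex symbol} is a tuple $t=(\mu;e_1,\dots,e_k;t')$, where $\mu\in\{0,1\}$, $k\ge0$, the $e_j$ are edge symbols, and $t'$ is a vertex symbol or $\emptyset$. Its \emph{height} is the largest height among $e_1,\dots,e_k,t'$, where $\emptyset$ has height $0$.
\item An \emph{edge symbol} is a triple $(t,\nu,\sigma)$, where $t$ is a vertex symbol, $\nu\in\{0,1\}$ and $\sigma\in\{+,-\}$. Its height is one more than that of $t$.
\end{itemize}
Let $a$ be a field with values in the $\ell_2$-space on edge symbols, and suppose that $|a|\le1/2$. Define a field $g=\Phi(z,a)$, indexed by vertex symbols, by downward induction on the layer:
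\begin{equation}\label{eq:Phi}
g_t(i,x):=\tfrac1{300}\,z(i,x)\,z(i-1,x)^\mu\,g_{t'}(i+1,x)\prod_{j=1}^ka_{e_j}(i,x).
\end{equation}
Here $g_\emptyset:=1$, and $g_{t'}(J+1,x):=0$ for $t'\ne\emptyset$. Put $\psi(i,x):=(z(i,x),\,z(i,x)z(i-1,x))\in\mathbb C^2$.

\begin{lemma}\label{lem:Phi}
We have $|\Phi(z,a)|\le1$ and $|\Phi(z,a)-\Phi(z',a')|\le M(|\psi-\psi'|+|a-a'|)$, where $\psi'$ is defined from $z'$.
\end{lemma}
\begin{proof}
The vector $300g(i,x)$ is the tensor product of $\psi(i,x)$, of $\bigoplus_{k\ge0}a(i,x)^{\otimes k}$, and of $1\oplus g(i+1,x)$. Inductively these have norms at most $17$, $2$ and $2$, which gives the first claim. On the ball of radius $1/2$, the second factor is a Lipschitz function of $a(i,x)$ with constant $\sum_kk2^{1-k}=4$. Changing one factor at a time therefore gives
\[|g-g'|(i,x)\le\tfrac12\big(|\psi-\psi'|(i,x)+|a-a'|(i,x)+|g-g'|(i+1,x)\big),\]
and iterating this proves the second claim.
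\end{proof}

We now define fields $a_h$ and $g_h$, supported on the symbols of height exactly $h$. Let $g_0:=\Phi(z,0)$. For $h=1,\dots,m$ in turn, put
\[b_h:=Wg_{h-1},\qquad\theta_h:=8\cdot4^{-h}\tau_h,\qquad\chi_h^+:=\min\{1,\theta_h/|b_h|\},\qquad\chi_h^-:=1-\chi_h^+,\]
with $\chi_h^+=1$ where $b_h=0$. For each vertex symbol $t$ of height $h-1$, let
\begin{equation}\label{eq:a}
(a_h)_{(t,\nu,+)}:=\frac{\xi_h^\nu\,\chi_h^+\,(b_h)_t}{300\,\tau_h},\qquad(a_h)_{(t,\nu,-)}:=\frac{\xi_h^\nu\,\chi_h^-\,(b_h)_t}{300}.
\end{equation}
Finally, let $a_{\le h}:=a_1+\dots+a_h$ and $g_h:=\Phi(z,a_{\le h})-\Phi(z,a_{\le h-1})$. By~\eqref{eq:Phi}, $g_h$ is the part of $\Phi(z,a_{\le h})$ indexed by symbols of height $h$. Note that $b_h$ and $\chi_h^\pm$ depend only on $z$ and $\xi_1,\dots,\xi_{h-1}$.

By induction, $|a_h|,|g_h|\le4^{-h}$. Indeed, $|g_{h-1}|\le4^{1-h}$ implies $|b_h|\le8\cdot4^{-h}$. As the vector $(1,\xi_h)$ has norm at most $5$, we get $|a_h|\le\frac5{300}\cdot16\cdot4^{-h}$. So $|a_{\le h}|\le1/2$, as the definition requires, and Lemma~\ref{lem:Phi} gives $|g_h|\le M|a_h|\le4^{-h}$. The same bounds show that
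\begin{equation}\label{eq:nonstage}
\text{if $h\geq1$ is not a stage, then}\quad\chi_h^+=1\quad\text{and}\quad|g_h|\le M|Wg_{h-1}|.
\end{equation}
The map $b_h(p)\mapsto\chi_h^+(p)b_h(p)$ is the nearest-point projection onto a ball, so it is $1$-Lipschitz. Hence, for two runs of the construction, with possibly different $\omega$ and $P$, we have
\begin{equation}\label{eq:adiff}
|a_h-a_h'|\le|\xi_h-\xi_h'|+\tau_h^{-1}|b_h-b_h'|.
\end{equation}

\begin{lemma}\label{lem:lipschitz}
For any $\omega$ and $\omega'$, we have $\|g_h(\omega)-g_h(\omega')\|_2\le9\cdot3^h\Lambda_h\|\omega-\omega'\|_2$.
\end{lemma}
\begin{proof}
Let $D_h:=\|\psi-\psi'\|_2+\sum_{j\le h}\|a_j-a_j'\|_2$. Lemma~\ref{lem:Phi} gives $\|g_h-g_h'\|_2\le D_h$. We have $D_0\le9\|\omega-\omega'\|_2$, and \eqref{eq:adiff} gives $D_h\le(1+\tau_h^{-1})D_{h-1}+\|\omega-\omega'\|_2$. The claim follows by induction.
\end{proof}

\subsection{Truncation is rare}
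The next lemma is the only place where we use the girth.

\begin{lemma}\label{lem:homogeneous}
Suppose that $G$ has girth greater than $2h$, where $h\ge1$. Then, for every layer $i$ and all $y,y'\in[n]$,
\[\big|\,\E|g_h|(i,y)-\E|g_h|(i,y')\,\big|\le8\cdot3^h\Lambda_h\,d^{h+1}/n.\]
\end{lemma}
\begin{proof}
The breadth-first trees of depth $h$ at $y$ and $y'$ are isomorphic, and each has at most $2d^h$ vertices. Extend an isomorphism between them to a permutation $\pi$ of $[n]$ that fixes all vertices outside both trees. Put $P'(x,x'):=P(\pi(x),\pi(x'))$, and let $Z$ be the set of rows in which $P$ and $P'$ differ. Every vertex of $Z$ is moved by $\pi$ or has a neighbour that is moved, so $|Z|\le8d^{h+1}$. No vertex of $Z$ is at distance less than $h$ from $y$.

Run the construction with $P'$ in place of $P$ and with the same $\omega$. Relabelling the variables by $\pi$ shows that $g_h'(i,y)$ has the same distribution as $g_h(i,y')$. Let
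\[D_j(x):=\max_{i'}\sum_{l\le j}|a_l-a_l'|(i',x),\]
so that $D_0=0$ and, by Lemma~\ref{lem:Phi}, $|g_j-g_j'|(i',x)\le D_j(x)$ in every layer $i'$. Since $b_j-b_j'=W(g_{j-1}-g_{j-1}')+(P-P')g_{j-1}'$, inequality~\eqref{eq:adiff} gives
\[D_j\le\tau_j^{-1}\big((I+P+\Pi)D_{j-1}+2\cdot\one_Z\big).\]
Therefore $D_h\le2\Lambda_h\sum_{j<h}(I+P+\Pi)^j\one_Z$. Now $(I+P+\Pi)^j=(I+P)^j+(3^j-2^j)\Pi$, and $(I+P)^j\one_Z$ vanishes at $y$ for $j<h$. So $D_h(y)\le3^h\Lambda_h|Z|/n$ for every $\omega$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:tail}
For every stage $h\le m$ and every set $X$ of positions,
\[\mathbb P\big(\chi_h^-(p)>0\text{ for all }p\in X\big)\le\exp(-\delta^{-h/8}|X|).\]
\end{lemma}
\begin{proof}
We will find a real field $Y\ge|b_h|$ such that, with $\beta:=(C\delta^{1/4})^h$, we have $\E Y(p)\le\beta$ for all $p$, and $\omega\mapsto Y$ is $\beta$-Lipschitz into $\ell_2$. This suffices. Indeed, $\sum_{p\in X}Y(p)$ then has mean at most $\beta|X|$ and Lipschitz constant at most $\beta\sqrt{|X|}$, while on the event in question it is at least $\theta_h|X|$. As $\delta$ is small, $\theta_h\ge100\delta^{-h/16}\beta$, so Lemma~\ref{lem:concentration} gives the stated bound.

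If $h=1$, take $Y:=|b_1|$. For each $i$, the vectors $g_0(i,y)$, $y\in[n]$, are independent and identically distributed. The rows of $W$ sum to zero, so $\E Y(i,x)^2\le\sum_yW(x,y)^2\le\delta^2$. By Lemma~\ref{lem:lipschitz}, $Y$ is $9\delta$-Lipschitz.

Now let $h=4k\ge4$. There is no stage strictly between $k$ and $4k$. Starting from $|g_k|\le1$ and applying~\eqref{eq:nonstage} repeatedly, we find that in every layer $i$,
\begin{equation}\label{eq:l2}
\Big(\frac1n\sum_x|g_j|(i,x)^2\Big)^{1/2}\le\delta^{j-k}\qquad\text{for }k\le j<4k.
\end{equation}
If $h\ge r/\gamma$, then $\sqrt n\le\delta^{-2k}$, so $|b_h|\le\sqrt n\,\delta^{3k}\le\delta^k$. We may then take $Y$ to be the constant $\delta^k$.

Otherwise $4k\le r$, so $G$ has girth greater than $4k$ and $d^{4k}\le n\delta^{4k}$. Put $u:=|g_{2k}|$. By~\eqref{eq:l2}, we have $\Pi u\le\delta^k$. Using~\eqref{eq:nonstage} and then~\eqref{eq:powers},
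\[|b_h|\le M^{2k-1}(P+\Pi)^{2k}u\le M^{2k-1}W^{2k}u+(4\delta)^k=:Y.\]
The stages up to $2k$ have sum at most $4k/3$, so $\Lambda_{2k}\le\delta^{-k/6}$. By Lemma~\ref{lem:lipschitz}, the Lipschitz constant of $Y$ is at most $\delta^{2k}\cdot9\cdot3^{2k}\delta^{-k/6}\le(81\delta)^k$. By Lemma~\ref{lem:homogeneous}, the field $\E u$ varies within each layer by at most
\[8\cdot3^{2k}\delta^{-k/6}d^{2k+1}/n\le(72\delta)^k.\]
Since $W$ annihilates constants and has absolute row sums at most $2$, we get $\E Y\le4^k(72\delta)^k+(4\delta)^k$, as required.
\end{proof}

\subsection{Proof of the diagram lemma}
\begin{proof}[Proof of Lemma~\ref{lem:diagram}]
Call the edges of $Q$ outside the core \emph{outer}, and direct them away from the core. An outer link is then directed from partner to anchor, so each vertex has at most one outgoing outer link. The \emph{height} $h(e)$ of an outer step $e$ is the largest number of steps on a directed path that begins with $e$. Let $m_o$ be the number of outer steps, and let $m_c$ and $m_b$ be as in Lemma~\ref{lem:core}, so that $m=m_o+m_c+m_b$.

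Each $2$-edge-connected component of $Q$ is a subgraph of $H$, and $c(Q)$ is the sum of their cycle ranks. Writing $\rho=\rho(H)$, we therefore have
\begin{equation}\label{eq:rank}
n^{c(Q)}\le\rho^{m_c}\le\delta^{-m_c}.
\end{equation}

\textbf{Step 1: Remove the injectivity constraints.} For each vertex $u$ and each height $h$ that occurs among the outer steps leaving $u$, \emph{flag} exactly one such step of height $h$. Let $i(u)$ be the layer of $u$, and let $\mu(u)\in\{0,1\}$ indicate whether $u$ is marked. Given a labelling $\varphi$, let $p_e:=(i(u),\varphi(u))$ for each outer step $e$ with tail $u$, and define
\[\mathcal M(\varphi):=\prod_{u\in V(Q)}z(i(u),\varphi(u))\,z(i(u)-1,\varphi(u))^{\mu(u)}\prod_{e\text{ flagged}}\xi_{h(e)}(p_e).\]
The first product is squarefree exactly when $\varphi$ is proper, and in that case so is the second. Hence $\val(Q)=\E\sum_\varphi w(\varphi)\mathcal M(\varphi)$, where the sum is over all labellings.

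A \emph{signing} $\sigma$ gives each outer step a sign, which must be $+$ if the height of the step is not a stage. Since $\chi_h^++\chi_h^-=1$, and by~\eqref{eq:nonstage},
\begin{equation}\label{eq:signings}
\val(Q)=\sum_\sigma\E\sum_\varphi w(\varphi)\mathcal M(\varphi)\prod_{\text{outer steps }e}\chi_{h(e)}^{\sigma(e)}(p_e).
\end{equation}
Put $\eta:=1/\log(1/\delta)$. We say that $\sigma$ is \emph{overloaded at $h$} if more than $\eta m/h^2$ steps of height $h$ are negative.

\textbf{Step 2: Discard the overloaded signings.} Group the overloaded signings according to the least stage $h$ at which they are overloaded, and to their signs on the steps of height at most $h$. There are at most $m2^m$ groups. Summing within a group removes all the factors $\chi_j^\pm$ with $j>h$.

Fix a group and a labelling $\varphi$. The remaining factors $\chi_j^\pm$ do not depend on $\xi_h$, so we may average over $\xi_h$ first. The result is zero unless distinct tails of outer steps of height $h$ have distinct positions. If they do, then the negative steps of height $h$ give at least $\eta m/(\Delta h^2)$ distinct positions $p_e$, and the product vanishes unless $\chi_h^->0$ at all of them. By Lemma~\ref{lem:tail}, this has probability at most
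\[\exp\Big(-\frac{\delta^{-h/8}\eta m}{\Delta h^2}\Big)\le\delta^m.\]
Here we used that $\delta^{-h/8}/h^2\ge\delta^{-1/8}\ge\Delta\log^2(1/\delta)$, as $\delta\le\kappa^{-128}$.

The factors $\chi_j^\pm$ lie in $[0,1]$, and the remaining part of $\mathcal M(\varphi)$ has absolute value at most $C^m$. Summing along a spanning tree of $Q$ shows that $\sum_\varphi|w(\varphi)|\le n2^m$. So the overloaded signings contribute at most $n(C\delta)^m$ to~\eqref{eq:signings} in absolute value. By~\eqref{eq:rank} and~\eqref{eq:hyp}, this is at most $n^{1-c(Q)}(C/\kappa)^m$.

\textbf{Step 3: Sum over the outer trees.} Fix $\omega$ and a signing $\sigma$ that is not overloaded at any stage. Working from the leaves inwards, we assign symbols as follows. An outer step $e$ with head $v$ receives $(t(v),\nu,\sigma(e))$, where $\nu$ indicates whether $e$ is flagged. A vertex $u$ receives $t(u):=(\mu(u);e_1,\dots,e_k;t')$. Here $e_1,\dots,e_k$ are the symbols of the outer steps leaving $u$, in any order, and $t'$ is the symbol of the head of the outer link leaving $u$, or $\emptyset$ if there is none. The height of each outer step equals the height of its symbol.

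Let $g:=\Phi(z,a_{\le m})$. Summing over the labels outside the core, and using~\eqref{eq:Phi} at each vertex and~\eqref{eq:a} at each outer step, shows that the sum over $\varphi$ in~\eqref{eq:signings} equals
\begin{equation}\label{eq:reduced}
300^{|Q|+m_o}\prod_{e\colon\sigma(e)=+}\tau_{h(e)}\cdot\sum_{\varphi\text{ labelling of }Q^\circ}w(\varphi)\prod_{u\in V(Q^\circ)}g_{t(u)}(i(u),\varphi(u)).
\end{equation}
Let $N_h$ be the number of outer steps of height $h$. Each step of height $h+1$ has its own step of height $h$ below it, so $N_1\ge N_2\ge\cdots$. The ratio of two consecutive stages is at most $16/\gamma$. Hence $m_o\le(16/\gamma)\sum_hhN_h$, where the sum is over the stages. The reciprocals of the stages sum to at most $4/3$, so
\[\prod_{e\colon\sigma(e)=+}\tau_{h(e)}\le\prod_{\text{stages }h}\delta^{\frac h8(N_h-\eta m/h^2)}\le e^m\delta^{\gamma m_o/128}\le e^m\kappa^{-m_o}.\]

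\textbf{Step 4: Sum over the core.} Since $|g|\le1$, Lemma~\ref{lem:core} applies to the last sum in~\eqref{eq:reduced}. As $\delta\le1/\kappa$, we have $\min\{1,\delta^s\}\le\kappa^{-s}$ for every real $s$. By~\eqref{eq:rank}, the absolute value of that sum, multiplied by $n^{c(Q)}$, is therefore at most
\[n2^m(\delta\rho)^{m_c}\min\{1,\delta^{m_b-m_c/2}\}\le n2^m(\delta\rho\sqrt\kappa)^{m_c}\kappa^{-m_b}\le n2^m\kappa^{-m_c-m_b}.\]
There are at most $2^m$ signings. Together with Steps~2 and~3, this gives $n^{c(Q)}|\val(Q)|\le n(C/\kappa)^m$. The lemma follows on taking $C_{\ref{thm:technical}}$ large enough.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem~\ref{thm:technical}}
This deduction follows Chen and Zhang~\cite[Sections~2.2, 2.3 and~3.3]{CZ}. We give it in full, as our pieces may contain cycles.

\textbf{Step 1: Write the number of embeddings as an integral.} A \emph{placement} is a piece $S$ together with an injection $f\colon V(S)\to[n]$. Its weight is $n^{c(S)-1}\prod_{uv\in E(S)}W(f(u),f(v))$. A \emph{family} $L$ is a possibly empty set of placements with disjoint domains and disjoint images. Let $D(L)$ and $Y(L)$ be the unions of its domains and of its images, and let $w(L)$ be the product of its weights. For $A\subseteq V(H)$ and $B\subseteq[n]$, put
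\[F_A(s;B):=\sum_{L\colon D(L)\subseteq A,\ Y(L)\cap B=\emptyset}w(L)\,s^{|A\setminus D(L)|},\qquad F_A:=F_A(s;\emptyset).\]
We claim that
\begin{equation}\label{eq:integral}
\int_0^\infty e^{-t}F_{V(H)}(t/n)\,dt=n^{-n}\sum_\pi\prod_{uv\in E(H)}\big(1+nW(\pi(u),\pi(v))\big),
\end{equation}
where $\pi$ ranges over the bijections from $V(H)$ to $[n]$. Indeed, consider a set of $k$ edges of $H$ that covers $v$ vertices, and an injection of these vertices into $[n]$. The corresponding product of entries of $W$ has coefficient $n^{k-n}(n-v)!$ on both sides. Since $1+nW(x,y)=nP(x,y)$, the right-hand side of~\eqref{eq:integral} is a positive multiple of the number of embeddings of $H$. So it suffices to show that the integral is positive.

\textbf{Step 2: Delete a vertex.} Let $x\in A$. A family in which no domain contains $x$ contributes to $sF_{A\setminus\{x\}}$. The other families contribute $\sum_{L_1}w(L_1)F_{A\setminus D(L_1)}(s;Y(L_1))$, where $L_1$ consists of a single placement with $x\in D(L_1)\subseteq A$. By inclusion--exclusion, for all $A'$ and $B$,
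\[F_{A'}(s;B)=\sum_L(-1)^{|L|}w(L)F_{A'\setminus D(L)}(s;Y(L)),\]
where $L$ ranges over the families with $D(L)\subseteq A'$ in which every image meets $B$. Applying this repeatedly, and stopping when $L$ is empty, gives
\begin{equation}\label{eq:deletion}
F_A=sF_{A\setminus\{x\}}+\sum_{x\in U\subseteq A}k_{x,U}F_{A\setminus U}.
\end{equation}
Here $k_{x,U}$ is the sum of $(-1)^{q-1}\prod_iw(L_i)$ over all sequences $L_1,L_2,\dots$ of nonempty families such that $L_1$ is as above, the sets $D(L_i)$ partition $U$, and every image in $L_{i+1}$ meets $Y(L_i)$. The number $q$ is the total number of placements in the sequence.

\textbf{Step 3: Bound the coefficients.} Given such a sequence, let the anchor of a piece in $L_{i+1}$ be its first vertex whose image lies in $Y(L_i)$, and let its partner be the vertex of $D(L_i)$ with the same image. This gives a diagram rooted at $x$, whose $i$th layer is $D(L_i)$, together with a proper labelling. Conversely, each properly labelled diagram rooted at $x$ arises from exactly one sequence. Thus $k_{x,U}$ is the sum of $(-1)^{q-1}n^{c(Q)-q}\val(Q)$ over the diagrams $Q$ with root $x$ and vertex set $U$, where $q$ is the number of pieces.

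Fix $q$ pieces, with $m$ edges and $v\le2m$ vertices in total. There are at most $2^v$ choices for the anchors, and at most $v^{q-1}\le(q-1)!\,e^v$ choices for the partners. By Lemma~\ref{lem:diagram}, these pieces contribute at most $(q-1)!\,n^{1-q}\varepsilon^m$ to $\sum_U16^{|U|}|k_{x,U}|$, where $\varepsilon:=(32e)^2/(10^6\Delta)$.

A breadth-first search encodes a piece with $j$ edges through a given vertex by a $j$-subset of $[j+1]\times[\Delta]$, so there are at most $(2e\Delta)^j$ such pieces. Let $y:=\sum_{j\ge1}(2e\Delta\varepsilon)^j<1/2$. The sum of $\varepsilon^{e(S)}$ is at most $y$ over the pieces $S$ containing $x$, and at most $ny$ over all pieces. The $q-1$ pieces not containing $x$ are unordered, so
\begin{equation}\label{eq:criterion}
\sum_{U\ni x}16^{|U|}|k_{x,U}|\le\sum_{q\ge1}n^{1-q}\,y\,(ny)^{q-1}<1.
\end{equation}

\textbf{Step 4: Show that the integral is positive.} Suppose first that $s\ge1/8$. We show by induction on $|A|$, starting from $F_\emptyset=1$, that $F_A\ge(s-\frac1{16})F_{A\setminus\{x\}}>0$ for all $x\in A$. The induction hypothesis gives $0<F_{A\setminus U}\le16^{|U|-1}F_{A\setminus\{x\}}$ whenever $x\in U\subseteq A$. By~\eqref{eq:criterion}, the sum in~\eqref{eq:deletion} then has absolute value at most $\frac1{16}F_{A\setminus\{x\}}$, as needed. In particular, $F_{V(H)}(s)\ge(s-1/8)^n$.

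If $0\le s\le1/8$, then \eqref{eq:deletion} and~\eqref{eq:criterion} give $|F_A|\le(3/16)^{|A|}$, again by induction. So the integral in~\eqref{eq:integral} is at least
\[e^{-n/8}\frac{n!}{n^n}-\Big(\frac3{16}\Big)^n\ge e^{-9n/8}-\Big(\frac3{16}\Big)^n>0.\]
This proves Theorem~\ref{thm:technical}.\qed

\subsection{Upper bounds}
\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Apply Theorem~\ref{thm:technical} with $\delta=\lambda/d$ and $r=1$. Then $\delta^\gamma=\exp(-\log^2(d/\lambda)/\log n)$. As $\Delta\geq2$, both conditions in~\eqref{eq:hyp} hold if the constant in Theorem~\ref{thm:linear} is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $D:=\lfloor d/(100\lambda)\rfloor$, which we may assume is large, and let $G'$ be the $d'$-regular spanning subgraph given by Lemma~\ref{lem:sparsify}. Put
\[\delta:=C_0/\sqrt D\qquad\text{and}\qquad r:=\max\Big\{1,\frac{\log n}{2\log(240D)}\Big\}.\]
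Since $d'/\delta\le(240D)^2$, either $r=1$, or $G'$ has girth greater than $r$ and $(d'/\delta)^r\le n$. Moreover, $\gamma\ge\log(1/\delta)/(2\log(240D))\ge1/5$. So~\eqref{eq:hyp} holds provided that $\delta\rho(H)\le\kappa^{-640}$. This is the case if the constant in Theorem~\ref{thm:main} is large enough, and then $G'$ contains $H$.
\end{proof}

\subsection{Lower bounds}
\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
The upper bound follows from Theorem~\ref{thm:main}. As $R(H)\ge1$, for the lower bound we may assume that $X$ is large, in which case $X\le n$. Put $d:=40\lfloor\sqrt X/2000\rfloor$. If $\Delta(H)>d/20$, then no $(d/20)$-regular graph contains $H$, and we are done by Lemma~\ref{lem:CGJ}. Otherwise $X=\rho(H)=n^{c(F)/e(F)}$ for some connected $F\subseteq H$ with $c(F)\ge1$ and $e(F)\le dn/40$.

If $c(F)=1$, then $F$ contains a cycle of length at most $e(F)=\log n/\log X$. Lemma~\ref{lem:sparsify}, applied to $K_n$ with $D=\lfloor X/240\rfloor$, gives a graph of larger girth whose spectral ratio is $\Omega(\sqrt X)$.

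If $c(F)\ge2$, let $G$ be a uniformly random $d$-regular graph on $[n]$. We use a standard switching argument. Let $E_0$ be a set of at most $dn/40$ pairs, and let $uv\notin E_0$. A $d$-regular graph containing $E_0\cup\{uv\}$ has at least $dn/2$ ordered edges $xy$ outside $E_0$ with $x\notin N(u)\cup\{u\}$ and $y\notin N(v)\cup\{v\}$. Replacing $uv,xy$ by $ux,vy$ gives a $d$-regular graph containing $E_0$, and each graph arises at most $d^2$ times in this way. Hence, conditioned on containing $E_0$, the graph $G$ contains $uv$ with probability at most $2d/n$. The expected number of copies of $F$ in $G$ is therefore at most
\[n^{|F|}(2d/n)^{e(F)}=n^{1-c(F)}(2d)^{e(F)}\le(2d/\sqrt X)^{e(F)}\le1/25.\]
By Lemma~\ref{lem:CGJ}, some $(n,d,C\sqrt d)$-graph contains no copy of $F$, and so $R(H)=\Omega(X^{1/4})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:constant}]
By Corollary~\ref{cor:threshold}, it suffices to show that $\rho(H_n)=O(1)$ if and only if $H_n$ is $\Omega(\log n)$-path-degenerate. Any subgraph of an $\ell$-path-degenerate graph $H$ can be dismantled by deleting vertices of degree at most one, and paths of at least $\ell$ vertices of degree two. The first operation preserves the dimension of the cycle space. The second lowers it by at most one and removes at least $\ell$ edges. So $\rho(H)\le n^{1/\ell}$.

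Conversely, suppose that $\rho(H)\le K$, where $K\ge2$, and let $F\subseteq H$ be connected with minimum degree at least two. Then $e(F)/c(F)\ge\log n/\log K$. Either $F$ is a cycle, or it is a subdivision of a multigraph with minimum degree at least three, which has fewer than $3c(F)$ edges. In both cases $F$ contains a path on at least $\log n/(3\log K)-1$ vertices of degree two.
\end{proof}

\section{Concluding remarks}
Our conditions on the host graph involve $H$ only through $\Delta$ and $\rho(H)$, so they give universality. For instance, fix $\Delta$ and $K$, and let $d$ be a sufficiently large even constant. By Lemma~\ref{lem:CGJ} and Theorem~\ref{thm:main}, a random $d$-regular graph typically contains all $n$-vertex graphs $H$ with $\Delta(H)\le\Delta$ and $\rho(H)\le K$ simultaneously. The same holds for non-bipartite Ramanujan graphs of large constant degree.

The square in Theorem~\ref{thm:main} comes only from Lemma~\ref{lem:sparsify}, which gives up a square root in the spectral ratio in exchange for girth. It would be interesting to know whether $R(H)\le\Delta^{O(1)}\rho(H)$ for all $H$. The exponent of $\Delta$ in our proof is large, and we have not tried to optimise it.

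Finally, we use the bound on $\|W\|$ throughout. Our argument therefore does not apply to the combinatorial expanders of~\cite{DMMPS,HY}, and we leave open whether Corollary~\ref{cor:constant} has an analogue in that setting.

\end{document}
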